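\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\def\R{{\mathbb{R}}}
\def\lam{\lambda}
\def\gam{\gamma}
\def\om{\omega}
\def\nula{\nu_\lam}
\def\wh{\widehat}
\def\wt{\widetilde}
\newcommand{\Ek}{{\mathcal E}}
\newcommand{\Fk}{{\mathcal F}}
\newcommand{\Ik}{{\mathcal I}}
\newcommand{\Mk}{{\mathcal M}}
\newcommand{\eps}{{\varepsilon}}

\begin{document}

\title[Smoothness of typical Bernoulli convolutions]{Smoothness of typical Bernoulli convolutions with parameter close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s proved in 1940 that for every $k$ there is $a_k<1$ such that the Bernoulli convolution $\nula$ has a $C^k$ density for almost every $\lam\in(a_k,1)$. We find the asymptotics of the best threshold: $1-a_k\sim(\log 2)/k$. More precisely, as $\lam\to1$ outside a null set, the Fourier transform of $\nula$ decays with exponent $(1-o(1))\log 2/|\log\lam|$, and no parameter does better. For other digits and weights the constant is given by a Mahler measure. The main step is to show that, for almost every ratio close to one, \emph{every} geometric progression with this ratio is nearly equidistributed modulo one.
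\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

The regularity of sums of random geometric series has been studied since the 1930s, see \cite{sixty} for the history. For $\lam\in(0,1)$ the Bernoulli convolution $\nula$ is the law of $\sum_{j\ge0}\om_j\lam^j$, where $\om_j\in\{0,1\}$ are independent fair bits. With the notation $e(x)=e^{2\pi ix}$, its Fourier transform is
\begin{equation}\label{eq-prod}
\wh{\nu}_\lam(\xi)=\int e(\xi x)\,d\nula(x)=\prod_{j=0}^\infty\frac{1+e(\xi\lam^j)}{2}\,.
\end{equation}
The decay exponent of a compactly supported probability measure $\nu$ is
$$
\gam(\nu)=\sup\bigl\{\gam\ge0:\ \wh\nu(\xi)=O(|\xi|^{-\gam})\ \mbox{as}\ |\xi|\to\infty\bigr\}.
$$
It counts the derivatives of the density up to a bounded error: if $\gam(\nu)>k+1$, then $\nu$ has a density in $C^k(\R)$, and if $\nu$ has such a density, then $\gam(\nu)\ge k$. The natural quantity to compare it with is the similarity dimension
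$$
s(\lam)=\frac{\log2}{|\log\lam|}\,.
$$
It is easy to see that $\gam(\nula)\le s(\lam)$ for all $\lam$. Equality holds at Wintner's parameters $\lam=2^{-1/k}$, where $\nula$ is a convolution of $k$ uniform distributions \cite{wintner}. On the other hand, $\gam(\nula)=0$ when $1/\lam\in(1,2)$ is a Pisot number \cite{erdos1} or a Salem number, see \cite{sixty}.

In this paper we ask how smooth $\nula$ is for a typical $\lam$ close to $1$. Let
$$
a_k=\inf\bigl\{a\in(0,1]:\ \nula\ \mbox{has a density in $C^k(\R)$ for a.e.}\ \lam\in(a,1)\bigr\}.
$$
Erd\H{o}s \cite{erdos2} proved that $a_k<1$, and Kahane \cite{kahane} used the same argument to estimate the dimension of the exceptional set. The bound $\gam(\nula)\le s(\lam)$ gives $a_k\ge2^{-1/k}$. This leaves the following

\medskip

{\bf Problem.} {\em How fast does $\gam(\nula)$ grow as $\lam\to1$ through typical parameters, and how fast does $a_k$ tend to $1$?}

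\medskip

Let us recall what is known. Solomyak \cite{solo} proved that $\nula$ has an $L^2$ density for a.e.\ $\lam>1/2$ and a continuous density for a.e.\ $\lam>2^{-1/2}$. Shmerkin \cite{shm} obtained both statements outside a set of dimension zero, with $L^2$ replaced by any $L^q$, $q<\infty$. For explicit parameters, absolute continuity and continuity of the density are studied in \cite{varju,KK}. Peres and Schlag \cite{PS} showed that for a.e.\ $\lam$ in an interval of transversality, such as $[1/2,0.668]$ (see \cite{ShSo}),
\begin{equation}\label{eq-PS}
\int|\wh{\nu}_\lam(\xi)|^2(1+|\xi|)^{\sigma-1}\,d\xi<\infty\ \ \mbox{for all}\ \sigma<s(\lam).
\end{equation}
This implies $\gam(\nula)\ge(s(\lam)-1)/2$ on that interval. Since $\gam(\nula)\ge m\gam(\nu_{\lam^m})$ by (\ref{eq-prod}), it follows that $\gam(\nula)\ge0.2\,s(\lam)$ for a.e.\ $\lam$ near $1$. Thus the order of growth is known. As far as we are aware, the constant has not been determined. Note that even if (\ref{eq-PS}) were available on all of $(1/2,1)$, this reasoning would only give the constant $1/2$.

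Our main result (Theorem~\ref{th-main}) is that the constant is $1$. To first order, a typical Bernoulli convolution is as smooth as Wintner's examples.

The reason is a fact about distribution modulo one. The mean of $\log|\cos\pi x|$ is $-\log2$, so the product (\ref{eq-prod}) is as small as we want whenever the numbers $\xi\lam^j$ that exceed $1$ are nearly equidistributed modulo one. The theorems of Weyl and Koksma (see \cite{KN}) give equidistribution for almost all geometric progressions. Here, however, $\xi$ is chosen after $\lam$, and we need {\em all} progressions with the given ratio. Exact equidistribution is then impossible: for every ratio there are progressions which are not even dense modulo one \cite{mathan,poll}. We show that for a typical ratio close to $1$ the discrepancy is nevertheless small, uniformly in the initial term (Theorem~\ref{th-disc}).

The proof goes as follows. We cut the progression into blocks of length $N\approx1/|\log\lam|$. If a small proportion of the blocks are biased, we pick one power of $\lam$ at random from each of several biased blocks and add these powers. The resulting finite random sum takes very many values, but it has a large Fourier coefficient. Regarded as functions of the parameter, its values satisfy a transversality condition of bounded order, so on short parameter intervals they are approximated by a large separated family of polynomials. Theorem~\ref{th-poly} says that such a family has no large Fourier coefficients at most points.

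Several ingredients come from earlier work. Transversality was introduced by Pollicott and Simon \cite{posi} and developed in \cite{solo,PS}; Benjamini and Solomyak \cite{BS} applied it to finite sums, at scales far below the size of the last term. Theorem~\ref{th-poly} is a relative of the restricted projection theorem of Gan, Guo and Wang \cite{GGW}, which rests on decoupling for the moment curve \cite{BDG}. We can afford moments of very high order, so the classical iteration from Vinogradov's mean value theorem (see \cite[Ch.\,5]{vaughan}) is enough. We combine it with the reduction from a cone to a curve used by Pramanik and Seeger \cite{PrSe} and with the regularization of trees used by Bourgain \cite{bourgain}. The only results quoted in the proofs are van der Corput's lemma and the Erd\H{o}s--Tur\'an inequality.

The method has its limits. It gives the leading term as $\lam\to1$, but not the exact value of $\gam(\nula)$ for a fixed typical $\lam$, and it does not apply to any specific parameter.

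\section{Results}

Put
$$
\eps(\lam)=\Bigl(\log\frac1{1-\lam}\Bigr)^{-1/15}.
$$
There exist $\lam_0\in(1/2,1)$ and a set $\Ek$ of Lebesgue measure zero for which the next three theorems hold.

\begin{theorem}\label{th-main}
There is an absolute constant $C_1$ such that
\begin{equation}\label{eq-main}
\forall\,\lam\in(\lam_0,1)\setminus\Ek,\ \ \ \bigl(1-C_1\eps(\lam)\bigr)\,s(\lam)\le\gam(\nula)\le s(\lam).
\end{equation}
Consequently,
\begin{equation}\label{eq-ak}
\lim_{k\to\infty}k(1-a_k)=\log2.
\end{equation}
\end{theorem}

{\bf Remarks.} 1. The integral in (\ref{eq-PS}) converges for $\sigma<2\gam(\nula)$. Hence the Sobolev dimension of $\nula$, that is, the supremum of all $\sigma$ for which it converges, is at least $(2-o(1))s(\lam)$ for typical $\lam\to1$. In particular, it is not equal to the similarity dimension.

2. If (\ref{eq-main}) held with $\Ek=\emptyset$, then Salem numbers could not accumulate at $1$. This is a well-known special case of Lehmer's problem.

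3. We made no attempt to optimize the exponent $1/15$.

\medskip

The same exceptional set works for all integer digits and all weights. Let $p(z)=\sum_bp_bz^b$ be a polynomial with $p_b\ge0$ and $p(1)=1$. Denote by $\nu_{\lam,p}$ the law of $\sum_{j\ge0}\om_j\lam^j$, where the $\om_j$ are independent and equal to $b$ with probability $p_b$. The Mahler measure of $p$ is
$$
\Mk(p)=\exp\int_0^1\log|p(e(x))|\,dx\in(0,1].
$$

\begin{theorem}\label{th-digits}
{\bf (i)} For every $\lam\in(0,1)$,
$$
\gam(\nu_{\lam,p})\le\frac{|\log\Mk(p)|}{|\log\lam|}\,.
$$

{\bf (ii)} There exists $C_2=C_2(p)$ such that for every $\lam\in(\lam_0,1)\setminus\Ek$,
$$
\gam(\nu_{\lam,p})\ge\frac{|\log\Mk(p)|-C_2\,\eps(\lam)}{|\log\lam|}\,.
$$
\end{theorem}

{\bf Remark.} For the biased Bernoulli convolution with weights $p_0,p_1$ we have $\Mk(p)=\max\{p_0,p_1\}$.

\medskip

We now come to geometric progressions. Let
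$$
D_n(t,\lam)=\sup_{I}\Bigl|\frac1n\#\bigl\{1\le j\le n:\ t\lam^{-j}\bmod1\in I\bigr\}-|I|\Bigr|,
$$
where the supremum is over all intervals $I\subset[0,1)$.

\begin{theorem}\label{th-disc}
There is an absolute constant $C_3$ such that
$$
\forall\,\lam\in(\lam_0,1)\setminus\Ek,\ \ \ \limsup_{n\to\infty}\ \sup_{1\le t\le2}D_n(t,\lam)\le C_3\,\eps(\lam).
$$
\end{theorem}

{\bf Remark.} Shifting the index and changing the sign, we obtain $\limsup_nD_n(t,\lam)\le C_3\eps(\lam)$ for every real $t\ne0$.

\medskip

These results are deduced from a statement about arbitrary finite sets of polynomials. We identify a real polynomial of degree at most $d$ with its vector of coefficients in $\R^{d+1}$, and use the maximum norm on this space.

\begin{theorem}\label{th-poly}
Let $d\ge2$, let $c=1/(20d^6)$, and let $R$ be sufficiently large in terms of $d$. Suppose that $\Fk\subset[-R,R]^{d+1}$ is a set of at least $R^3$ polynomials, any two of which are at distance at least $1$. Then the set
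$$
E=\Bigl\{x\in[0,1]:\ \max_{1\le t\le2}\Bigl|\frac1{\#\Fk}\sum_{P\in\Fk}e\bigl(tP(x)\bigr)\Bigr|\ge R^{-c}\Bigr\}
$$
has Lebesgue measure at most $R^{-c}$.
\end{theorem}

{\bf Remark.} The constant polynomials with integer values show that $R^3$ cannot be replaced by $R$. What matters for us is that the exponent $3$ does not depend on $d$.

\section{Proofs}

We write $A\ll B$ for $A=O(B)$. We start with two standard facts.

\begin{lemma}\label{lem-dens}
Let $z_1,\ldots,z_{2d^2}$ be independent and uniform in $[-1,1]$, and fix signs $\sigma_v=\pm1$. Then the random vector $\bigl(\sum_v\sigma_vz_v^j\bigr)_{j=1}^d$ has a bounded, compactly supported density on $\R^d$.
\end{lemma}

{\em Proof.} By van der Corput's lemma \cite[Ch.\,VIII]{stein},
$$
\Bigl|\int_{-1}^1e(b_1z+\cdots+b_dz^d)\,dz\Bigr|\ll_d(1+|b|)^{-1/d}.
$$
Thus the characteristic function of our vector is $O_d((1+|b|)^{-2d})$, which is integrable on $\R^d$. \qed

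\medskip

Let $Q\ge2$ be an integer. By an interval of level $l$ we mean an interval $[bQ^{-l},(b+1)Q^{-l})\subset[0,1)$ with $b$ an integer. It is {\em occupied} by a set if it meets this set.

\begin{lemma}[cf.\ \cite{bourgain}]\label{lem-tree}
Suppose that a non-empty set $X_0\subset[0,1)$ has at most one point in each interval of level $H$. Then there exist $X\subset X_0$ and integers $m_1,\ldots,m_H\in[1,Q]$ such that every interval of level $l-1$ occupied by $X$ contains exactly $m_l$ occupied intervals of level $l$, and
$$
m_1\cdots m_H=\#X\ge(2\log_2Q+2)^{-H}\,\#X_0.
$$
\end{lemma}

{\em Proof.} Treat the levels in the order $l=H,H-1,\ldots,1$. When we reach level $l$, all occupied intervals of this level contain equally many points. Sort the occupied intervals of level $l-1$ according to the largest power of $2$ not exceeding the number of their occupied children. Keep the class with the most points, let $m_l$ be the corresponding power of $2$, and keep exactly $m_l$ children of each interval in this class. The number of points drops by a factor of at most $2(\log_2Q+1)$. \qed

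\medskip

{\em Proof of Theorem~\ref{th-poly}.} In this proof the implied constants depend only on $d$. Put
$$
J=5d^4,\qquad Q=\lfloor R^{1/J}\rfloor,
$$
so that $Q^J\le R\ll Q^J$ and $R^c\ll Q$. Suppose that $E$ has measure greater than $R^{-c}$. For $x\in E$ choose $t_x\in[1,2]$ and a complex number $\zeta_x$ of modulus one such that
\begin{equation}\label{eq-large}
\frac{\zeta_x}{\#\Fk}\sum_{P\in\Fk}e\bigl(t_xP(x)\bigr)\ge R^{-c}.
\end{equation}

Take one point of $E$ from each interval of level $J+d$ that meets $E$. This gives at least $R^{-c}Q^{J+d}$ points. By the pigeonhole principle, there is $t_*\in[1,2]$ such that a proportion at least $Q^{-d}$ of them satisfy
\begin{equation}\label{eq-tstar}
|t_x-t_*|\le Q^{-d}.
\end{equation}
Apply Lemma~\ref{lem-tree} to these points, with $H=J+d$. We obtain a set $X$ and numbers $m_l$ with
$$
\prod_{l=1}^{J+d}\frac Q{m_l}\ll R^cQ^d(\log Q)^{J+d}\ll Q^{d+2}\le Q^{2d}.
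$$
For $0\le i<J$ let $\Delta_i=\prod_{l=i+1}^{i+d}(Q/m_l)$. Each factor $Q/m_l\ge1$ occurs in at most $d$ of these products, hence
\begin{equation}\label{eq-Delta}
\prod_{i=0}^{J-1}\Delta_i\ll Q^{2d^2}.
\end{equation}

For an interval $I$ occupied by $X$ define
$$
g_I(P)=\frac1{\#(X\cap I)}\sum_{x\in X\cap I}\zeta_x\,e\bigl(t_xP(x)\bigr),\qquad P\in\R^{d+1}.
$$
This is a trigonometric sum with frequencies $t_x(1,x,\ldots,x^d)$, and $|g_I|\le1$. Since $X$ is regular, $g_I$ is the average of $g_{I'}$ over the occupied children $I'$ of $I$. Fix a Schwartz function $w_0\ge0$ on $\R^{d+1}$ such that $w_0\ge1$ on $[-2,2]^{d+1}$ and $\wh w_0$ is supported in $[-1,1]^{d+1}$. Let $w(P)=w_0(P/R)$, and for $0\le i\le J$ set
$$
\Ik_i=\max_I\int_{\R^{d+1}}|g_I(P)|^{2d^2(J-i)}\,w(P)\,dP,
$$
where $I$ runs over the occupied intervals of level $i$. Clearly, $\Ik_J\ll R^{d+1}$. We claim that
\begin{equation}\label{eq-step}
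\Ik_i\ll\Ik_{i+1}\,\Delta_i^{2d^2}\prod_{\substack{1\le j\le d\\ (i+1)j\le J}}Q^{-j},\qquad0\le i<J.
\end{equation}

Let $I$ be an occupied interval of level $i$, and let $\kappa=2d^2(J-i-1)$, which is an even integer. By convexity, $|g_I|^\kappa$ is at most the average of $|g_{I'}|^\kappa$ over the occupied children. It is therefore enough to bound
\begin{equation}\label{eq-mixed}
\int|g_I|^{2d^2}\,|g_{I'}|^\kappa\,w\,dP
\end{equation}
for each child $I'$. Expand the first factor. Then (\ref{eq-mixed}) becomes the average, over all $x_1,\ldots,x_{2d^2}\in X\cap I$, of a number of modulus one times
\begin{equation}\label{eq-term}
\int e\Bigl(\sum_v\sigma_vt_{x_v}P(x_v)\Bigr)\,|g_{I'}(P)|^\kappa\,w(P)\,dP,
\end{equation}
where $\sigma_v=1$ for $v\le d^2$ and $\sigma_v=-1$ otherwise. Each integral (\ref{eq-term}) has modulus at most $\Ik_{i+1}$, so it remains to estimate the proportion of those which do not vanish.

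Expanding $|g_{I'}|^\kappa$ as well, and using the support of $\wh w$, we see that (\ref{eq-term}) vanishes unless there are $y_1,\ldots,y_\kappa\in X\cap I'$ and signs $\sigma'_v$ such that
$$
\Bigl|\sum_v\sigma_vt_{x_v}x_v^j+\sum_v\sigma'_vt_{y_v}y_v^j\Bigr|\le\frac1R\ \ \mbox{for}\ 0\le j\le d.
$$
Let $y$ be the left endpoint of $I'$. By the binomial theorem, the same holds with $x_v-y$ and $y_v-y$ in place of $x_v$ and $y_v$ in the powers, and with $2^d/R$ on the right. Since $|y_v-y|\le Q^{-(i+1)}$, we get
$$
\sum_v\sigma_vt_{x_v}(x_v-y)^j=O\bigl(Q^{-(i+1)j}+R^{-1}\bigr).
$$
Put $z_v=Q^i(x_v-y)\in[-1,1]$. If $(i+1)j\le J$, then $R^{-1}\le Q^{-(i+1)j}$. Multiplying by $Q^{ij}$ and using (\ref{eq-tstar}), we arrive at
\begin{equation}\label{eq-system}
\sum_v\sigma_vz_v^j=O(Q^{-j})\ \ \mbox{whenever}\ 1\le j\le d\ \mbox{and}\ (i+1)j\le J.
\end{equation}

Now choose the $x_v$ independently and uniformly in $X\cap I$, and then replace each of them by an independent uniform point of its interval of level $i+d$. This moves $z_v$ by at most $Q^{-d}$, so (\ref{eq-system}) is preserved, with a larger constant. Every occupied interval of level $i+d$ in $I$ has probability $(m_{i+1}\cdots m_{i+d})^{-1}$. Hence the new variables $z_v$ are independent, lie in $[-1,1]$, and have density at most $\Delta_i$. By Lemma~\ref{lem-dens}, the probability of (\ref{eq-system}) is $\ll\Delta_i^{2d^2}\prod_jQ^{-j}$, where the product is over the indices $j$ in (\ref{eq-system}). This proves (\ref{eq-step}).

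A given $j\le d$ occurs in (\ref{eq-step}) for exactly $\lfloor J/j\rfloor$ values of $i$, and $\sum_{j=1}^dj\lfloor J/j\rfloor\ge dJ-d^2$. Write $g=g_{[0,1)}$. Iterating (\ref{eq-step}) and using (\ref{eq-Delta}), we obtain
\begin{equation}\label{eq-upper}
\int|g|^{10d^6}w\,dP=\Ik_0\ll R^{d+1}\,Q^{4d^4}\,Q^{-dJ+d^2}\ll R\,Q^{5d^4}\le R^2.
\end{equation}

On the other hand, by (\ref{eq-large}) the average of $g$ over $\Fk$ is at least $R^{-c}$. Thus $|g(P)|\ge R^{-c}/2$ for at least $R^{3-c}/2$ polynomials $P\in\Fk$. The function $g$ has Lipschitz constant $O(1)$, so $|g|\ge R^{-c}/4$ on a cube of side comparable to $R^{-c}$ around each of them. For large $R$ these cubes are disjoint and lie in $[-2R,2R]^{d+1}$. Therefore,
$$
\int|g|^{10d^6}w\,dP\gg R^{3-c(10d^6+d+2)}\ge R^{7/3}.
$$
This contradicts (\ref{eq-upper}) when $R$ is large. \qed

\medskip

Next we fix the parameters for the application. For a large integer $N$ let
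$$
\theta=(\log N)^{-1/14},\qquad M=\Bigl\lfloor\frac{\theta\log N}4\Bigr\rfloor,\qquad\ell=\Bigl\lceil\frac{16}\theta\Bigr\rceil,
$$
$$
K=2\ell+1,\qquad d=\Bigl\lceil\frac{4K}\theta\Bigr\rceil,\qquad c=\frac1{20d^6}\,.
$$
As $N\to\infty$, the number $M$ is comparable to $\theta^{-13}$, and $c$ is comparable to $\theta^{12}$. Hence there is $N_0$ such that for all $N\ge N_0$,
\begin{equation}\label{eq-par1}
\ell M\ge2\log N,\qquad M\ge12\log(1+\ell M),\qquad 8e^2\le N^{1/2},
\end{equation}
and
\begin{equation}\label{eq-par2}
\frac1M\le\frac c4\,,\qquad\frac{4\log(1/\theta)}{\log N}\le\frac c2\,,\qquad\theta\le\frac12\,.
\end{equation}

The following lemma provides transversality of order $K$. The point is that $K$ is of order $1/\theta$, which is much smaller than $\log N$.

\begin{lemma}\label{lem-trans}
Let $N\ge N_0$ and $i\ge0$. Consider a finite sum
$$
h(u)=\sum_{l\ge0}\bigl(e^{-\alpha_lu}-e^{-\alpha'_lu}\bigr),\qquad\alpha_l,\alpha'_l\in[i+lM,\,i+lM+1],
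$$
with $|\alpha_0-\alpha'_0|\ge1/N$. Then there is $b_N>0$, depending only on $N$, such that
$$
\forall\,u\in[1,2],\ \ \ \max_{0\le j\le K}|h^{(j)}(u)|\ge b_N\,(i+1)^{-K}e^{-iu}.
$$
\end{lemma}

{\em Proof.} Adding terms with $\alpha_l=\alpha'_l$, we can assume that all $l\le\ell$ occur in the sum. We use the classical device of removing exponentials by a differential operator. Let
$$
q(z)=(z-\alpha'_0)\prod_{l=1}^\ell(z-\alpha_l)(z-\alpha'_l).
$$
This polynomial has degree $K$, and
$$
q\Bigl(-\frac{d}{du}\Bigr)h(u)=q(\alpha_0)e^{-\alpha_0u}+\sum_{l>\ell}\bigl(q(\alpha_l)e^{-\alpha_lu}-q(\alpha'_l)e^{-\alpha'_lu}\bigr).
$$
Since $M\ge2$, we have $|q(\alpha_0)|\ge1/N$, so the first term has modulus at least $e^{-2}N^{-1}e^{-iu}$. For $l>\ell$,
$$
|q(\alpha_l)|,\ |q(\alpha'_l)|\le(1+lM)^{3\ell}\le e^{lM/4},
$$
by (\ref{eq-par1}) and the fact that $y^{-1}\log(1+y)$ decreases. Thus the sum over $l>\ell$ has modulus at most
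$$
2e^{-iu}\sum_{l>\ell}e^{-3lM/4}\le4N^{-3/2}e^{-iu}\le\tfrac12e^{-2}N^{-1}e^{-iu}.
$$
It follows that $|q(-d/du)h(u)|\ge\frac12e^{-2}N^{-1}e^{-iu}$. The absolute values of the coefficients of $q$ add up to at most $(i+\ell M+2)^K$, and the lemma follows. \qed

\medskip

\begin{proposition}\label{prop-weyl}
Let $N\ge N_0$. For a.e.\ $u\in[1,2]$, the number $\lam=e^{-u/N}$ has the following property: for every compact set $T\subset(0,\infty)$,
\begin{equation}\label{eq-weyl}
\limsup_{n\to\infty}\ \sup_{t\in T}\Bigl|\frac1n\sum_{j=1}^ne(t\lam^{-j})\Bigr|\le4\theta.
\end{equation}
\end{proposition}

{\em Proof.} Now $N$ is fixed, and the implied constants may depend on it. For an integer $i\ge0$ let
$$
B_i=\Bigl\{i,\,i+\frac1N,\ldots,i+\frac{N-1}N\Bigr\},\qquad W_i(\xi,u)=\frac1N\sum_{\alpha\in B_i}e\bigl(\xi e^{-\alpha u}\bigr).
$$
Thus $W_i$ is the average of $e(\xi\lam^j)$ over the block $iN\le j<(i+1)N$. Let $m$ be a large integer, and put $L=m\log2$ and $R=2^{m+1}=2e^L$. We call $u\in[1,2]$ {\em $m$-bad} if there exists $\xi\in[2^m,2^{m+1}]$ such that
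\begin{equation}\label{eq-bad}
\#\bigl\{0\le i\le(1-\theta)L/u:\ |W_i(\xi,u)|\ge\theta\bigr\}\ge\theta L.
\end{equation}
We will show that for large $m$ the set of $m$-bad parameters has measure at most $R^{-c/2}$.

Divide $[1,2]$ into intervals of length $\tau=1/\lceil R^{2/d}\rceil$, and let $U=[u_0,u_0+\tau]$ be one of them. Put $r=\lfloor4L/\log N\rfloor$. We call a set $S$ of integers in $[0,(1-\theta)L/u_0]$ {\em admissible} if it has $r$ elements, all congruent modulo $M$. By (\ref{eq-par2}), for large $m$ the number of admissible sets is at most
\begin{equation}\label{eq-count}
M\,2^{L/M+1}\le R^{c/2}.
\end{equation}
If $u\in U$ is $m$-bad, then at least $\theta L/M\ge r$ of the indices in (\ref{eq-bad}) lie in one residue class. So there exist an admissible $S$ and $t\in[1,2]$ with
\begin{equation}\label{eq-bias}
\prod_{i\in S}|W_i(2^mt,u)|\ge\theta^r\ge R^{-c/2},
\end{equation}
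where we used (\ref{eq-par2}) again.

Fix an admissible $S$. For each of the $N^r$ choices of $\alpha=(\alpha_i)\in\prod_{i\in S}B_i$ let
$$
f_\alpha(u)=2^m\sum_{i\in S}e^{-\alpha_iu}.
$$
Then
\begin{equation}\label{eq-factor}
\prod_{i\in S}W_i(2^mt,u)=N^{-r}\sum_\alpha e\bigl(tf_\alpha(u)\bigr).
\end{equation}
Let $P_\alpha(x)$ be the Taylor polynomial of degree $d$ of $x\mapsto f_\alpha(u_0+\tau x)$ at $x=0$. On $[1,2]$ we have $|f_\alpha^{(j)}|\le2^m\sum_{i\ge0}(i+1)^je^{-i}$, which is at most $R$ for $j=0$ and is $O(R)$ for $j\le d+1$. Hence, for large $m$, all coefficients of $P_\alpha$ lie in $[-R,R]$, and
\begin{equation}\label{eq-taylor}
|f_\alpha(u_0+\tau x)-P_\alpha(x)|\ll R\tau^{d+1}\le R^{-1}\ \ \mbox{for}\ x\in[0,1].
\end{equation}

These polynomials are well separated. Indeed, let $\alpha\ne\alpha'$, and let $i\in S$ be the first index with $\alpha_i\ne\alpha'_i$. The function $2^{-m}(f_\alpha-f_{\alpha'})$ has the form required in Lemma~\ref{lem-trans}, if we insert a pair of equal exponents whenever $i+lM\notin S$. Since $iu_0\le(1-\theta)L$, there is $j\le K\le d$ with
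$$
|(f_\alpha-f_{\alpha'})^{(j)}(u_0)|\gg L^{-K}\,2^me^{-iu_0}\gg L^{-K}R^\theta.
$$
Moreover, $\tau^j\ge\tau^K\gg R^{-2K/d}\ge R^{-\theta/2}$. Thus the coefficients of $x^j$ in $P_\alpha$ and $P_{\alpha'}$ differ by $\gg L^{-K}R^{\theta/2}$, which exceeds $1$ for large $m$.

Finally, $N^r\ge e^{4L}/N\ge R^3$ for large $m$. So Theorem~\ref{th-poly} applies to $\Fk=\{P_\alpha\}$. If (\ref{eq-bias}) holds for $u=u_0+\tau x$ and some $t\in[1,2]$, then (\ref{eq-factor}) and (\ref{eq-taylor}) give
$$
\Bigl|N^{-r}\sum_\alpha e\bigl(tP_\alpha(x)\bigr)\Bigr|\ge R^{-c/2}-O(R^{-1})\ge R^{-c}.
$$
The set of such $u\in U$ therefore has measure at most $\tau R^{-c}$. All the lower bounds imposed on $m$ depend only on $N$. Summing over $S$ with the help of (\ref{eq-count}), and then over $U$, we get the bound $R^{-c/2}$ for the measure of the $m$-bad parameters.

By the Borel--Cantelli lemma, a.e.\ $u\in[1,2]$ is $m$-bad for only finitely many $m$. Fix such a $u$. Given $t\in T$ and a large $n$, put $\xi=t\lam^{-n}$ and choose $m$ with $2^m\le\xi<2^{m+1}$. Then $n/N=L/u+O_T(1)$, and
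$$
\frac1N\sum_{j=1}^ne(t\lam^{-j})=\frac1N\sum_{j=0}^{n-1}e(\xi\lam^j)=\sum_{0\le i\le L/u}W_i(\xi,u)+O_T(1).
$$
There are $\theta L/u+O(1)$ terms with $i>(1-\theta)L/u$. Of the others, fewer than $\theta L$ have modulus at least $\theta$, and the rest contribute at most $\theta L/u+O(1)$. The total is at most $(2+u)\theta L/u+O_T(1)$ in modulus, and (\ref{eq-weyl}) follows. \qed

\medskip

We can now define $\lam_0$ and $\Ek$. Let $\lam_0=e^{-1/N_0}$, and let $\Ek$ be the set of numbers $e^{-u/N}$, where $N\ge N_0$ and $u\in[1,2]$ is exceptional for $N$ in Proposition~\ref{prop-weyl}. This is a null set. For $\lam\in(\lam_0,1)\setminus\Ek$ we take $N=\lceil1/|\log\lam|\rceil$. Then $u=N|\log\lam|\in[1,2]$, so (\ref{eq-weyl}) holds, and
\begin{equation}\label{eq-eps}
\theta\log(1/\theta)\ll\eps(\lam)
\end{equation}
with an absolute constant.

\medskip

{\em Proof of Theorem~\ref{th-disc}.} By the Erd\H{o}s--Tur\'an inequality \cite[Ch.\,2]{KN}, for every integer $H\ge1$,
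$$
D_n(t,\lam)\ll\frac1H+\sum_{h=1}^H\frac1h\Bigl|\frac1n\sum_{j=1}^ne(ht\lam^{-j})\Bigr|.
$$
Take $H=\lceil1/\theta\rceil$ and apply (\ref{eq-weyl}) with $T=[1,2H]$. The upper limit in the theorem is then $O(\theta\log(1/\theta))$, and we conclude by (\ref{eq-eps}). \qed

\medskip

{\em Proof of Theorem~\ref{th-digits}.} Let $\psi(x)=\log|p(e(x))|\le0$, so that
\begin{equation}\label{eq-logs}
\log|\wh\nu_{\lam,p}(\xi)|=\sum_{j=0}^\infty\psi(\xi\lam^j).
\end{equation}

(i) The function $\psi$ is periodic and locally integrable, its mean is $\log\Mk(p)$, and $\psi(x)=O(|x|)$ near $0$. So its average over $[y,2y]$ is $\log\Mk(p)+O(1/y)$ for $y\ge1$, and it is $O(y)$ for $0<y\le1$. Averaging (\ref{eq-logs}) term by term, we get for $Y\ge1$
$$
\frac1Y\int_Y^{2Y}\log|\wh\nu_{\lam,p}(\xi)|\,d\xi=\frac{\log Y}{|\log\lam|}\,\log\Mk(p)+O_{\lam,p}(1).
$$
Hence every interval $[Y,2Y]$ contains a point $\xi$ with $|\wh\nu_{\lam,p}(\xi)|\gg_{\lam,p}Y^{-|\log\Mk(p)|/|\log\lam|}$, which proves (i).

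\medskip

(ii) Here the implied constants depend only on $p$. We first move the zeros of $p$ off the unit circle. Put $\rho=1-\theta$. If $|z|=|z_0|=1$, then
$$
|z-\rho z_0|^2=(1-\rho)^2+\rho|z-z_0|^2\ge\rho|z-z_0|^2.
$$
Factor $p$ into linear factors and replace every factor $z-z_0$ with $|z_0|=1$ by $\rho^{-1/2}(z-\rho z_0)$. Call the new polynomial $\wt p$, and let $\varphi(x)=\log|\wt p(e(x))|$. Then $\psi\le\varphi$. Expanding the logarithm of each factor in a power series, we see that
$$
\wh\varphi(0)=\log\Mk(p)+O(\theta),\qquad\sum_{h\ne0}|\wh\varphi(h)|\ll\log(1/\theta).
$$

Write a large $\xi>0$ as $t\lam^{-n}$, with $1\le t<1/\lam<2$. By (\ref{eq-logs}),
$$
\frac1n\log|\wh\nu_{\lam,p}(\xi)|\le\frac1n\sum_{j=1}^n\varphi(t\lam^{-j})\le\wh\varphi(0)+\sum_{h\ne0}|\wh\varphi(h)|\,\Bigl|\frac1n\sum_{j=1}^ne(|h|t\lam^{-j})\Bigr|.
$$
Apply (\ref{eq-weyl}) for each $h$. By dominated convergence and (\ref{eq-eps}),
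$$
\limsup_{\xi\to\infty}\frac1n\log|\wh\nu_{\lam,p}(\xi)|\le\log\Mk(p)+C_2\,\eps(\lam).
$$
Since $n\sim\log\xi/|\log\lam|$ and $|\wh\nu_{\lam,p}|$ is even, this proves (ii). \qed

\medskip

{\em Proof of Theorem~\ref{th-main}.} For $p(z)=(1+z)/2$ we have $\Mk(p)=1/2$, so (\ref{eq-main}) is a special case of Theorem~\ref{th-digits}.

If $\lam<2^{-1/k}$, then $\gam(\nula)\le s(\lam)<k$ by part (i) of that theorem, so $\nula$ has no density in $C^k(\R)$. Thus $a_k\ge2^{-1/k}$. In the other direction, fix $\eta\in(0,1)$ and let $k$ be large. For every $\lam\in(2^{-(1-\eta)/k},1)\setminus\Ek$ we have $\lam>\lam_0$ and $C_1\eps(\lam)\le\eta/2$, whence
$$
\gam(\nula)\ge\frac{1-\eta/2}{1-\eta}\,k>k+1.
$$
So $\nula$ has a density in $C^k(\R)$, and $a_k\le2^{-(1-\eta)/k}$. Since $\eta$ is arbitrary, (\ref{eq-ak}) follows. \qed

\begin{thebibliography}{99}

\bibitem{BS} I. Benjamini and B. Solomyak, {\em Spacings and pair correlations for finite Bernoulli convolutions}, Nonlinearity {\bf 22} (2009), 381--393.

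\bibitem{bourgain} J. Bourgain, {\em The discretized sum-product and projection theorems}, J. Anal. Math. {\bf 112} (2010), 193--236.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, {\em Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. {\bf 184} (2016), 633--682.

\bibitem{erdos1} P. Erd\H{o}s, {\em On a family of symmetric Bernoulli convolutions}, Amer. J. Math. {\bf 61} (1939), 974--976.

\bibitem{erdos2} P. Erd\H{o}s, {\em On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. {\bf 62} (1940), 180--186.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, {\em A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. {\bf 12} (2024).

\bibitem{kahane} J.-P. Kahane, {\em Sur la distribution de certaines s\'eries al\'eatoires}, Bull. Soc. Math. France, M\'em. {\bf 25} (1971), 119--122.

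\bibitem{KK} S. Kittle and C. Kogler, {\em On $L^p$ density of self-similar measures and Bernoulli convolutions}, preprint (2026), arXiv:2611.17277.

\bibitem{KN} L. Kuipers and H. Niederreiter, {\em Uniform Distribution of Sequences}, Wiley, 1974.

\bibitem{mathan} B. de Mathan, {\em Numbers contravening a condition in density modulo 1}, Acta Math. Acad. Sci. Hungar. {\bf 36} (1980), 237--241.

\bibitem{PS} Y. Peres and W. Schlag, {\em Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. {\bf 102} (2000), 193--251.

\bibitem{sixty} Y. Peres, W. Schlag and B. Solomyak, {\em Sixty years of Bernoulli convolutions}, Fractal Geometry and Stochastics II, Progr. Probab. {\bf 46}, Birkh\"auser, 2000, 39--65.

\bibitem{posi} M. Pollicott and K. Simon, {\em The Hausdorff dimension of $\lam$-expansions with deleted digits}, Trans. Amer. Math. Soc. {\bf 347} (1995), 967--983.

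\bibitem{poll} A. D. Pollington, {\em On the density of sequence $\{n_k\xi\}$}, Illinois J. Math. {\bf 23} (1979), 511--515.

\bibitem{PrSe} M. Pramanik and A. Seeger, {\em $L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. {\bf 129} (2007), 61--103.

\bibitem{shm} P. Shmerkin, {\em On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. {\bf 189} (2019), 319--391.

\bibitem{ShSo} P. Shmerkin and B. Solomyak, {\em Zeros of $\{-1,0,1\}$ power series and connectedness loci for self-affine sets}, Experiment. Math. {\bf 15} (2006), 499--511.

\bibitem{solo} B. Solomyak, {\em On the random series $\sum\pm\lam^n$ (an Erd\H{o}s problem)}, Ann. of Math. {\bf 142} (1995), 611--625.

\bibitem{stein} E. M. Stein, {\em Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

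\bibitem{varju} P. P. Varj\'u, {\em Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. {\bf 32} (2019), 351--397.

\bibitem{vaughan} R. C. Vaughan, {\em The Hardy--Littlewood Method}, 2nd ed., Cambridge University Press, 1997.

\bibitem{wintner} A. Wintner, {\em On convergent Poisson convolutions}, Amer. J. Math. {\bf 57} (1935), 827--838.

\end{thebibliography}

\end{document}
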